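\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}

\newcommand{\vb}{\mathbf{v}}
\newcommand{\wb}{\mathbf{w}}
\newcommand{\yb}{\mathbf{y}}
\newcommand{\zb}{\mathbf{z}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\kb}{\mathbf{k}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\xib}{\boldsymbol{\xi}}
\newcommand{\omb}{\boldsymbol{\omega}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Pb}{\mathsf{P}}
\newcommand{\emax}{e_{\max}}
\newcommand{\negl}{O(N^{-\infty})}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{\textbf{Mixing times of Kac's master equation for soft and Maxwellian molecules without angular cutoff}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the time that Kac's gas of $N$ molecules in $\R^3$ needs to reach equilibrium in total variation from the worst initial state, when the angular kernel is singular. For soft potentials, with collision rate $r^{-2\alpha}$ at large relative speed $r$, this time is of order $N^{\alpha}$ and the cutoff phenomenon does not occur. On that scale the distance to equilibrium converges to a profile given by the extinction time of a self-similar fragmentation. For Maxwellian molecules, Maxwell's own kernel included, and symmetric data, the distance falls abruptly from one to zero at time $\kappa^{-1}\log N$, where $\kappa$ is an explicit functional of the kernel.
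\end{abstract}

{\small\noindent\textbf{Keywords}: Kac master equation; Maxwellian molecules; mixing time; self-similar fragmentation; soft potentials; uniform integrability}

\section{Introduction and main results}\label{sect:intro}

The subject of this paper is \emph{Kac's master equation} for a spatially homogeneous gas of $N$ molecules,
\begin{equation}\label{eq:master}
\frac{\partial h}{\partial t}(V,t)=\frac1N\sum_{i<j}\Phi(|\vb_j-\vb_i|)\int_{S^2}[h(V_*,t)-h(V,t)]\,
b\Big(\frac{\vb_j-\vb_i}{|\vb_j-\vb_i|}\cdot\omb\Big)u_{S^2}(\ud\omb).
\end{equation}
The question is how long its solutions take to reach equilibrium in total variation, when $N$ is large and the intermolecular forces have infinite range.

Here $V=(\vb_1,\dots,\vb_N)$ varies on the sphere
$$\SN:=\Big\{V\in(\R^3)^N:\ \sum_i\vb_i=\mathbf 0,\ \sum_i|\vb_i|^2=3N\Big\},$$
$h(\cdot,t)$ is a probability density w.r.t.\ the uniform probability measure $\sigma$ on $\SN$, and $u_{S^2}$ is the uniform probability measure on $S^2$. The configuration $V_*$ is obtained by replacing $\vb_i$ and $\vb_j$ with
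$$\vb_{i*}:=\vb_i+[(\vb_j-\vb_i)\cdot\omb]\,\omb,\qquad \vb_{j*}:=\vb_j-[(\vb_j-\vb_i)\cdot\omb]\,\omb .$$
The \emph{angular kernel} $b$ is even and satisfies, for some $s\in(0,1)$ and $c>0$,
\begin{equation}\label{eq:b}
\int_0^1x^2b(x)\,\ud x<+\infty,\qquad b(x)\ge c\,x^{-1-2s}\quad(0<x\le1).
\end{equation}
For \emph{Maxwellian molecules} $\Phi\equiv1$, and one puts $\alpha:=0$. For \emph{soft potentials} it is assumed that, for some $\alpha\in(0,2)$ and $\eta\in(0,2]$,
\begin{equation}\label{eq:Phi}
\Phi(r)=r^{-2\alpha}\quad(r\ge1),\qquad c\le\Phi(r)\le C\,r^{-2+\eta}\quad(0<r<1).
\end{equation}
A repulsive force proportional to the power $-k$ of the distance gives $\Phi(r)=r^{(k-5)/(k-1)}$ and $s=1/(k-1)$; see \cite{vil}. The exact kernels are therefore covered for $7/3<k\le5$. Those with $2<k\le7/3$ are covered after their singularity at zero relative speed has been weakened as in (\ref{eq:Phi}). The quantity to be studied is
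$$d_N(t):=\sup_h\tfrac12\|h_t-1\|_{L^1(\sigma)},$$
where $h_t$ is the solution with initial density $h$. The same supremum over symmetric densities, which describe identical molecules, is denoted by $d_N^{\rm sym}(t)$. The \emph{cutoff phenomenon} (unrelated to angular cutoff) occurs at time $t_N$ if, for every $\varepsilon\in(0,1)$, the distance tends to $1$ at $(1-\varepsilon)t_N$ and to $0$ at $(1+\varepsilon)t_N$.

The problem of the relaxation time for large $N$ goes back to Kac \cite{kac}. Spectral gaps bounded below uniformly in $N$ are known for his one-dimensional caricature \cite{jan} and for three-dimensional Maxwellian collisions \cite{cgl}. Mischler and Mouhot \cite{mm} obtained $N$-independent rates for the Wasserstein distance and the entropy per particle, for true Maxwellian molecules and for hard spheres. Rousset \cite{rou} obtained such rates for Maxwellian molecules, in Wasserstein distance, by a direct coupling. These results do not identify the order of the mixing time: the $L^2$ norm of the datum can be arbitrarily large, while the normalized distances are too weak to control total variation. Sharp results in total variation concern the caricature. For it, Pillai and Smith \cite{ps} showed that the mixing time has order $\log N$ in the present units, and conjectured the cutoff phenomenon. Jain and Mizgerd \cite{jm} have recently proved it for the walk started at a coordinate vector, at a time fixed by the extremal particle of a branching random walk. Theirs is the closest earlier work. It uses the passage to squared coordinates, which is not available when momentum is conserved. As for soft potentials without angular cutoff, the recent papers \cite{fm,lxz} treat the propagation of chaos, and even the order of the mixing time appears to have been unknown.

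A related idea was used by Dolera \cite{dol} to construct solutions of the Boltzmann equation for Maxwellian molecules with singular kernels. Collisions distribute energy with random weights of sum one. Hence a superlinear function of the energy, with suitable doubling properties, can be controlled uniformly in time and in the truncation of the kernel. Lemma \ref{lm:ui} below gives a similar estimate for $N$ molecules and for soft potentials, in a two-sided form with the exact rate. It shows that the energy of fast molecules evolves like a fragmentation. The rest of the paper proves that equilibrium follows almost as soon as the last fast fragment has disappeared.

The paper is arranged as follows. Subsection \ref{sect:meaning} gives a meaning to (\ref{eq:master}), Subsection \ref{sect:weights} introduces the weights and the fragmentation, and Subsection \ref{sect:main} states the results. All proofs are in Section \ref{sect:proofs}.

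\subsection{Meaning of the equation}\label{sect:meaning}

For a pair $(i,j)$ write $\vb_j-\vb_i=r\nb$ with $|\nb|=1$. Since $b$ is even, one can take $\omb=x\nb+\sqrt{1-x^2}\,\kb$, with $x\in[0,1]$ and $\kb$ a unit vector orthogonal to $\nb$. The collision keeps $\vb_i+\vb_j$ and $r$ fixed. It turns $\nb$ into $\nb_*=\nb-2x\omb$, by an angle $\theta$ with $\cos\theta=1-2x^2$. Let $\langle\cdot\rangle$ be the uniform average over $\kb$, and put $K^{ij}_xF(V):=\langle F(V_*)\rangle$. This is a self-adjoint Markov operator on $L^2(\sigma)$, and the right-hand side of (\ref{eq:master}) is understood as $Lh$, with
$$LF:=\frac1N\sum_{i<j}\Phi(r)\int_0^1\big(K_x^{ij}F-F\big)\,b(x)\,\ud x .$$
As in \cite{dol}, the average over $\kb$ removes the terms of first order in $x$. Indeed, $\langle\vb_{i*}-\vb_i\rangle=x^2r\nb$ and $|\vb_{i*}-\vb_i|=xr$, so that
\begin{equation}\label{eq:taylor}
|K_x^{ij}F-F|\le x^2r\,|\nabla_iF-\nabla_jF|+Cx^2r^2\sup|D^2F| .
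\end{equation}
When $F$ is symmetric, the first term is bounded by a multiple of the second.

Following Arkeryd's scheme, as used in \cite{dol}, let $L_n$ be the bounded operator obtained with $\Phi\wedge n$ and $b\wedge n$. Its Dirichlet form $\mathcal E_n$ increases with $n$, and $\mathcal E:=\sup_n\mathcal E_n$ is finite on Lipschitz functions. By the monotone convergence theorem for forms \cite{sim}, $e^{tL_n}$ converges strongly in $L^2(\sigma)$ to the symmetric Markov semigroup $P_t$ of $\mathcal E$. The semigroup and the convergence extend to $L^1(\sigma)$. The \emph{solution} of (\ref{eq:master}) is defined as $h_t:=P_th$. Put $H(h):=\int h\log h\,\ud\sigma$ and
$$D(h):=\frac1{2N}\sum_{i<j}\int_{\SN}\Phi(r)\int_0^1\Big\langle[h(V_*)-h(V)]\log\frac{h(V_*)}{h(V)}\Big\rangle b(x)\,\ud x\,\ud\sigma .$$

\begin{lm}\label{lm:exist}
For every density $h$ there is a c\`adl\`ag process $V(t)$ of unordered configurations, with law induced by $h_t\sigma$ at time $t$, such that $F(V(t))-\int_0^tLF(V(u))\,\ud u$ is a martingale for every symmetric $F\in C^2$. If $h$ is bounded, then
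\begin{equation}\label{eq:Htheorem}
H(h_t)+\int_0^tD(h_u)\,\ud u\le H(h).
\end{equation}
\end{lm}

\subsection{Weights, uniform integrability and fragmentation}\label{sect:weights}

In \cite{dore,dol}, the projection on $\ub\in S^2$ of a solution of the Boltzmann equation, with $\Phi\equiv1$ and integrable $b$, is represented as the law of $\sum_j\pi_j\,\boldsymbol\psi_j(\ub)\cdot\mathbf V_j$. The $\mathbf V_j$ are independent initial velocities and the $\boldsymbol\psi_j$ are random unit vectors. Each collision divides one of the squared weights $\pi_j^2$ in the proportions $1-x^2$ and $x^2$. Thus $\sum_j\pi_j^2=1$ and $\Ex\sum_j|\pi_j|^{2p}=e^{-\varphi(p)t}$, where
$$\varphi(p):=\int_0^1\big[1-x^{2p}-(1-x^2)^p\big]b(x)\,\ud x\qquad(p\ge1).$$
This function remains finite under (\ref{eq:b}). Set
$$\lambda:=\varphi(2)=2\int_0^1x^2(1-x^2)b(x)\,\ud x,\qquad \kappa:=\sup_{p\ge1}\frac{\varphi(p)}p .$$
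The number $\lambda$ is the optimal relaxation rate found in \cite{dore}, and $-\varphi(p)/p$ is the spectral function of \cite{bcg}.

\begin{lm}\label{lm:phi}
The supremum is attained at a single point $p_*\in(2,3)$, where $\varphi'(p_*)=\kappa$. Moreover, $\lambda/2<\kappa\le4\lambda/7<\varphi(3/2)$.
\end{lm}

Lemmata 6 and 7 of \cite{dol} combine $\sum_j\pi_j^2=1$ with the inequality $G(\pi_j^2e)\le\pi_j^2G(e)$, valid when $G(e)/e$ is non-decreasing. For $N$ molecules, or for soft potentials, the representation by independent summands is lost, but a similar estimate holds in infinitesimal form. Write $e_i:=|\vb_i|^2$, $\emax:=\max_ie_i$ and $\Gamma(F):=L(F^2)-2F\,LF$.

\begin{lm}\label{lm:ui}
Let $G\in C^2((0,+\infty))$ be positive, with $2G\le eG'\le KG$ and $e^2|G''|\le KG$ for some constant $K$. Put $G(0):=0$, $S_G:=\sum_iG(e_i)$ and
$$\mathcal AG(e):=\int_0^1\big[G((1-x^2)e)+G(x^2e)-G(e)\big]b(x)\,\ud x .$$
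For every $\delta>0$ there is a constant $C$, depending only on $\delta,K,b,\Phi$, such that on $\SN$
\begin{equation}\label{eq:ui}
\Big|LS_G-\sum_ie_i^{-\alpha}\mathcal AG(e_i)\Big|\le\delta\sum_ie_i^{-\alpha}G(e_i)+CNG(1).
\end{equation}
If $G(e)/e^p$ is non-decreasing, then $\mathcal AG\le-\varphi(p)G$. If $\Phi\equiv1$, then $\Gamma(S_G)\le C\sum_iG(e_i)^2$.
\end{lm}

For $\alpha>0$, formula (\ref{eq:ui}) points to the process in which a mass $a$ splits into $(1-x^2)a$ and $x^2a$ at rate $a^{-\alpha}b(x)\,\ud x$. This is the \emph{self-similar fragmentation} $X(t)=(X_1(t)\ge X_2(t)\ge\cdots)$ with index $-\alpha$ and no erosion. The following facts from its construction will be used; see \cite{bere,bert} and Chapter 3 of \cite{bertbook}. It is a Feller process on the compact set $\mathcal S$ of non-increasing, non-negative sequences with sum at most one, under pointwise convergence. Distinct masses evolve independently. Starting from a single mass $a$ instead of $1$ multiplies masses by $a$ and times by $a^\alpha$. If $f\in C^1([0,1])$ equals $1$ near $0$, the generator $\mathcal F$ acts on $\prod_if(a_i)$ by
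\begin{equation}\label{eq:frag}
\sum_ia_i^{-\alpha}\int_0^1\big[f((1-x^2)a_i)f(x^2a_i)-f(a_i)\big]b(x)\,\ud x\ \prod_{j\ne i}f(a_j).
\end{equation}
Let $\zeta:=\inf\{t:X_1(t)=0\}$ be the \emph{extinction time} of a single unit mass, and define
$$\mathfrak d_a(t):=1-\prod_{i:\,a_i>0}\Pb\big[\zeta\le t\,a_i^{-\alpha}\big]\quad(a\in\mathcal S),\qquad \mathfrak d(t):=\sup_{a\in\mathcal S}\mathfrak d_a(t).$$
Thus $\mathfrak d_a(t)$ is the probability that the fragmentation started at $a$ is not yet extinct at time $t$.

\subsection{Main results}\label{sect:main}

\begin{thm}\label{thm:soft}
Let (\ref{eq:b}) and (\ref{eq:Phi}) hold, and put $T_N:=(3N)^\alpha$. At every continuity point $t>0$ of the non-increasing function $\mathfrak d$,
$$\lim_{N\to\infty}d_N(tT_N)=\lim_{N\to\infty}d_N^{\rm sym}(tT_N)=\mathfrak d(t).$$
Moreover, $\mathfrak d(0+)=1$ and $0<\mathfrak d(t)\le C/t$ for all $t>0$. Hence the mixing time is of exact order $N^\alpha$, and the cutoff phenomenon does not occur. Finally, let $h^N$ be densities under which the ranked energy fractions $e_i/(3N)$ converge in probability to $a\in\mathcal S$. Then $\frac12\|h^N_{tT_N}-1\|_1\to\mathfrak d_a(t)$ at every continuity point $t>0$ of $\mathfrak d_a$.
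\end{thm}

\begin{thm}\label{thm:maxwell}
Let (\ref{eq:b}) hold, let $\Phi\equiv1$, and put $t_N:=\kappa^{-1}\log N$. For every $\varepsilon\in(0,1)$,
$$\lim_{N\to\infty}d_N^{\rm sym}((1-\varepsilon)t_N)=1,\qquad\lim_{N\to\infty}d_N^{\rm sym}((1+\varepsilon)t_N)=0 .$$
Moreover, $d_N(C\log N)\to0$ for a constant $C$ depending only on $b$.
\end{thm}

No assumption is made on the entropy of the data, on their moments beyond the energy, or on their chaoticity. In both theorems the slowest states have their energy concentrated on few molecules. For soft potentials most of the time is spent on the first splittings of that energy, so the randomness of these splittings persists in the limit. For Maxwellian molecules each of the $\log N$ energy scales takes a comparable time, and the fluctuations average out. The latter mechanism is the one found in \cite{jm} for the caricature. By Lemma \ref{lm:phi}, $t_N$ lies between $\frac74\lambda^{-1}\log N$ and $2\lambda^{-1}\log N$ for every kernel. Three cases are not treated here: hard potentials, the unmodified singularity of $\Phi$ at $r=0$ when $\alpha\ge1$, and the sharp constant in Theorem \ref{thm:maxwell} for non-symmetric data.

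\section{Proofs}\label{sect:proofs}

This section proves Lemmata \ref{lm:exist}--\ref{lm:ui}, then some tools common to both theorems, and then the theorems themselves. Throughout, $N$ is large, and $c,C$ denote positive constants independent of $N$ and of the initial density. A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-k})$ for every $k$, uniformly in the densities and times under consideration.

\subsection{Proof of Lemma \ref{lm:exist}}

By (\ref{eq:b})--(\ref{eq:taylor}), $L_nF\to LF$ uniformly on $\SN$ for every symmetric $F\in C^2$. These functions form a dense algebra on the compact space of unordered configurations. The jump processes generated by $L_n$ are therefore tight, and every limit point solves the martingale problem for $L$; see Sections 3.9 and 4.5 of \cite{ek}. The marginals are identified by $e^{tL_n}h\to P_th$.

Let $D_n$ be the entropy production of $L_n$. If $h$ is also bounded away from zero, then (\ref{eq:Htheorem}) holds with equality for $e^{tL_n}$ and $D_n$. Replace $D_n$ by $D_m\le D_n$, let $n\to\infty$ by Fatou's lemma, and let $m\to\infty$ by monotone convergence. For general bounded $h$, apply this to $(h+\varepsilon)/(1+\varepsilon)$ and use Fatou's lemma again. \qed

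\medskip
One consequence will be used repeatedly. Suppose $F\ge0$ and $LF\le-cF+\beta(t)$ up to a stopping time, with $c\ge0$ and $\beta\ge0$ deterministic. Then
\begin{equation}\label{eq:super}
e^{ct}F(V(t))+\int_t^Te^{cu}\beta(u)\,\ud u\qquad(0\le t\le T),
\end{equation}
stopped at that time, is a non-negative supermartingale.

\subsection{Proof of Lemma \ref{lm:phi}}

Put $q:=x^2(1-x^2)\le1/4$. For $p=2,3,4$ the bracket in the definition of $\varphi$ equals $2q$, $3q$ and $4q-2q^2$. Hence $\varphi(3)=3\lambda/2$ and $\varphi(4)\ge7\lambda/4$. The function $\varphi(p)-\lambda p/2$ is strictly concave and vanishes at $2$ and $3$, so it is positive exactly on $(2,3)$. This gives $\kappa>\lambda/2$ and the assertions on $p_*$.

For $p\in[2,3]$, concavity and $\varphi(1)=0$ yield $\varphi(p)\le\lambda\min\{p-1,(p+3)/4\}\le4\lambda p/7$. Lastly, with $y:=x+\sqrt{1-x^2}\in[1,\sqrt2]$,
$$1-x^3-(1-x^2)^{3/2}=\frac{2(y+2)}{(y+1)^2}\,q\ge(4-2\sqrt2)\,q .$$
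Thus $\varphi(3/2)\ge(2-\sqrt2)\lambda>4\lambda/7$. \qed

\subsection{Proof of Lemma \ref{lm:ui}}

By hypothesis $G(e)/e^2$ is non-decreasing and $G(e)/e^K$ is non-increasing. The function $\vb\mapsto G(|\vb|^2)$ is $C^2$, with Hessian bounded by $CG(e)/e$ on $\{|\vb|^2\le2e\}$. Assign each pair to its faster member $i$, breaking ties by the index. Let $\Theta_{ij}$ be the increment of $S_G$ in a collision of this pair. Taylor's formula, as in (\ref{eq:taylor}), gives
\begin{equation}\label{eq:incr}
|\langle\Theta_{ij}\rangle|\le Cx^2r^2G(e_i)/e_i,\qquad|\Theta_{ij}|\le Cx\,G(e_i).
\end{equation}
The second bound proves the estimate of $\Gamma(S_G)$. The bracket defining $\mathcal AG(e)$ is bounded in modulus by $Cx^2G(e)$. The inequality $\mathcal AG\le-\varphi(p)G$ follows from $G(ye)\le y^pG(e)$ for $y\le1$.

Suppose $|\vb_j|\le\varepsilon|\vb_i|$. The outgoing energies are then $(1-x^2)e_i+O(\varepsilon e_i)$ and $x^2e_i+O(\varepsilon e_i)$. On $[0,2e_i]$ the Lipschitz constant of $G$ is at most $CG(e_i)/e_i$. Using this for $x>x_0$ and (\ref{eq:incr}) for $x\le x_0$,
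$$\Big|\int_0^1\langle\Theta_{ij}\rangle b\,\ud x-\mathcal AG(e_i)\Big|\le CG(e_i)\Big[\int_0^{x_0}x^2b\,\ud x+\varepsilon\int_{x_0}^1b\,\ud x\Big].$$
If $e_i\ge4$, one also has $\Phi(r)=e_i^{-\alpha}(1+O(\varepsilon))$. Choose $x_0$ and then $\varepsilon$ so small that such a pair contributes $N^{-1}e_i^{-\alpha}\mathcal AG(e_i)$ to $LS_G$, up to an error $\delta(2N)^{-1}e_i^{-\alpha}G(e_i)$.

At most $3N/(\varepsilon^2e_i)$ indices $j$ satisfy $|\vb_j|>\varepsilon|\vb_i|$. For a pair assigned to $i$ one has $\Phi(r)r^2\le C\max\{1,e_i^{1-\alpha}\}$. By (\ref{eq:incr}), these indices cause a total error of at most
$$C\varepsilon^{-2}\max\{e_i^{-2},e_i^{-1-\alpha}\}\,G(e_i).$$
Since $\alpha<2$, this is less than $\frac\delta2e_i^{-\alpha}G(e_i)$ once $e_i$ exceeds a constant $e_0\ge4$. If $e_i\le e_0$, the pairs assigned to $i$ contribute at most $CG(1)$, and $e_i^{-\alpha}|\mathcal AG(e_i)|\le CG(1)$. Summation over $i$ gives (\ref{eq:ui}). \qed

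\subsection{Some preparatory results}

Let $\Delta$ be the Laplace--Beltrami operator of $\SN$, $Q_\tau:=e^{\tau\Delta}$ and $I(h):=\int|\nabla h|^2/h\,\ud\sigma$. The diffusion generated by $\Delta$ solves
\begin{equation}\label{eq:BM}
\ud V=\sqrt2\,\mathrm P(V)\,\ud B-\tfrac{3N-4}{3N}\,V\,\ud\tau,
\end{equation}
where $B$ is a Brownian motion in $\R^{3N}$ and $\mathrm P$ projects onto the tangent space. The Ricci curvature of $\SN$ is at least $1/2$. Hence the following classical relations hold for bounded densities \cite{bgl,bogl}:
\begin{gather}
H(h)=\int_0^\infty I(Q_\tau h)\,\ud\tau,\qquad H(h)\le I(h),\qquad H(Q_\tau h)\le e^{-\tau}H(h),\label{eq:heat1}\\
\tau\frac{|\nabla Q_\tau h|^2}{Q_\tau h}\le Q_\tau(h\log h)-Q_\tau h\log Q_\tau h,\qquad I(Q_\tau h)\le\min\Big\{I(h),\frac{H(h)}\tau\Big\},\label{eq:heat2}\\
4\tau H(Q_\tau h)\le W_2^2(h\sigma,\sigma).\label{eq:heat3}
\end{gather}
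Here $W_2$ is the quadratic Wasserstein distance for the geodesic metric, which is comparable to the Euclidean one. The inequalities (\ref{eq:heat2}) hold on $S^2$ as well.

Put $S_p:=\sum_ie_i^p$ for $p\ge2$. Lemma \ref{lm:ui} and (\ref{eq:BM}) give
\begin{equation}\label{eq:moments}
LS_p\le-\tfrac12\varphi(p)\sum_ie_i^{p-\alpha}+C_pN,\qquad
\Delta S_p\le\sum_i\big(C_pe_i^{p-1}-pe_i^p\big)\le C'_pN .
\end{equation}
Taking $p$ arbitrarily large in (\ref{eq:super}) gives the following fact, both for $V(t)$ and for the diffusion (\ref{eq:BM}).
\begin{enumerate}
\item[(M)] If $\emax\le N^\delta$ initially and $\delta'>\delta$, then the probability that $\emax$ exceeds $N^{\delta'}$ before time $N^2$ is negligible.
\end{enumerate}

The first lemma is a crude regularization estimate. It combines a commutator argument of H\"ormander's type with Nash's method.

\begin{lm}\label{lm:reg}
Let $g=h_t$ with $t\ge1$, and put $\tau_*:=e^{-N^3}$. Then $g\le e^{N^2}$ and $H(g)-H(Q_{\tau_*}g)=\negl$. Moreover, for every Borel set $A$ and every $\tau>0$,
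\begin{equation}\label{eq:bad}
\int_A\frac{|\nabla Q_\tau g|^2}{Q_\tau g}\,\ud\sigma\le\frac{2N^2}\tau\Big(\int_AQ_\tau g\,\ud\sigma\Big)^{1/2}.
\end{equation}
\end{lm}

\noindent\emph{Proof}: Let $E\subset\R^N$ be the hyperplane of vectors with zero sum, so that $\SN$ is a sphere in $E\otimes\R^3$. Let $\mathrm P_{ij}$ be the projection onto the difference of the $i$-th and $j$-th basis vectors, and put $\mathrm J_\ub:=\ub\times\cdot$ for $\ub\in S^2$. The matrices $X=\mathrm P_{ij}\otimes\mathrm J_\ub$ generate the rotations of $\vb_j-\vb_i$.

On functions of degree $l\ge1$ in $\nb$, the operator $K^{ij}_x$ is multiplication by the Legendre polynomial of degree $l$ evaluated at $1-2x^2$. This value is at most $1-cl^2x^2$ for $x\le c/l$. By (\ref{eq:b}), $\int(1-K_x^{ij})b\,\ud x\ge cl^{2s}$ on such functions. Hence, if $\mathcal E^0$ is the form with $\Phi\equiv1$,
\begin{equation}\label{eq:holder}
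\|f\circ e^{uX}-f\|_2^2\le CN|u|^{2s}\mathcal E^0(f)\qquad(u\in\R).
\end{equation}

The $\mathrm P_{ij}$ span the symmetric operators on $E$, and the commutators $[\mathrm P_{1i},\mathrm P_{1j}]$ span the antisymmetric ones. In both cases the coefficients are fixed multiples of matrix entries. Moreover,
$$[\mathrm P_{1i}\otimes\mathrm J_\ub,\mathrm P_{1j}\otimes\mathrm J_\ub]=[\mathrm P_{1i},\mathrm P_{1j}]\otimes\mathrm J_\ub^2,$$
and six suitable matrices $\mathrm J_\ub^2=\ub\otimes\ub-\mathrm{Id}$ span the symmetric $3\times3$ matrices. So every antisymmetric operator of norm one on $E\otimes\R^3$ is a combination, with bounded coefficients, of $O(N^2)$ operators of the form $X$ or $[X,X']$.

Let $f$ be a spherical harmonic of degree $k\ge1$ on $\SN$, with $\|f\|_2=1$. The squared norms of its derivatives along the $O(N^2)$ coordinate rotations of $E\otimes\R^3$ add up to $k(k+3N-5)$. Therefore its derivative along some $Y$ of the form $X$ or $[X,X']$ has norm at least $ckN^{-3}$. Harmonics of degree $k$ form an irreducible part of a $k$-th tensor power. On them, differentiation along $Y$ thus has norm at most $k\|Y\|\le2k$, and $\|f\circ\mathrm O-f\|_2\le k\|\mathrm O-\mathrm{Id}\|$ for every rotation $\mathrm O$. With $u:=1/(2k)$, the spectral theorem gives $\|f\circ e^{uY}-f\|_2\ge cN^{-3}$. On the other hand,
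$$e^{u[X,X']}=e^{\sqrt uX}e^{\sqrt uX'}e^{-\sqrt uX}e^{-\sqrt uX'}+O(u^{3/2}).$$
In either case (\ref{eq:holder}) yields $cN^{-3}\le CN^{1/2}k^{-s/2}\mathcal E^0(f)^{1/2}+Ck^{-1/2}$. Hence $\mathcal E^0(f)\ge cN^{-7}k^s$ for $k\ge N^7$.

Each $K_x^{ij}$ is a function of the Casimir operator of a group of isometries of $\SN$, so it commutes with $\Delta$. Also $\mathcal E\ge cN^{-\alpha}\mathcal E^0$. For the decomposition $f=\sum_kf_k$ of any $f$ into harmonics, it follows that
\begin{equation}\label{eq:subell}
\sum_kk^s\|f_k\|_2^2\le N^{10}\big(\mathcal E(f)+\|f\|_2^2\big).
\end{equation}

For $z\ge2$, the harmonics of degree at most $z-1$ span a space of dimension at most $z^{3N}$. This dimension is the squared norm, from $L^1$ to $L^2$, of the projection onto that space. For a bounded density $h$, the function $y(t):=\|h_t\|_2^2$ therefore satisfies
$$y\le z^{3N}+2z^{-s}N^{10}\big(y-\tfrac12y'\big).$$
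Choose $z=z(t)$ by $z^{3N}=y/2$. As long as $z^s\ge8N^{10}$, one gets $(z^{-s})'\ge cN^{-11}$. Hence $\|P_{1/2}\|_{1\to2}\le e^{CN\log N}$, and duality gives $g\le e^{N^2}$. Since $\mathcal E(h_t)\le\|h_{t-1/2}\|_2^2$, (\ref{eq:subell}) gives $\sum_kk^s\|g_k\|_2^2\le e^{N^2}$. The eigenvalue of $-\Delta$ in degree $k$ is at most $k^2$, so $\|g-Q_{\tau_*}g\|_2^2\le\tau_*^{s/2}e^{N^2}$. The assertion on the entropy follows, because $y\log y$ is $\frac12$-H\"older on $[0,e^{N^2}]$ with constant $Ce^{N^2}$.

Finally, put $w:=\int_AQ_\tau g\,\ud\sigma$. By (\ref{eq:heat2}) and Jensen's inequality, $\tau$ times the left-hand side of (\ref{eq:bad}) is at most
$$\int_AQ_\tau g\,\log\frac{e^{N^2}}{Q_\tau g}\,\ud\sigma\le w\Big(N^2+\log\frac1w\Big)\le2N^2\sqrt w .\qquad\qed$$

For $Z=(\zb_1,\dots,\zb_N)$ define
$$\mathcal C(V,Z):=\frac1N\sum_{i<j}\frac{|(\vb_i-\vb_j)\times(\zb_i-\zb_j)|^2}{1+|\vb_i-\vb_j|^2}.$$
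The next inequality is a weighted, infinitesimal variant of one due to Rousset \cite{rou}; see also \cite{dv}.

\begin{lm}\label{lm:geom}
Let $V\in\SN$, $0<\rho_i\le(1+e_i)^{-1}$ and $\bar\rho:=N^{-1}\sum_i\rho_i$. Let $\vartheta_\rho$ be the sum of the two smallest eigenvalues of the covariance matrix of $(N\bar\rho)^{-1}\sum_i\rho_i\delta_{\vb_i}$. For every $Z$ tangent to $\SN$ at $V$,
$$\bar\rho\,\vartheta_\rho\,|Z|^4\le2\,\mathcal C(V,Z)\sum_i|\zb_i|^2/\rho_i .$$
\end{lm}

\noindent\emph{Proof}: Pick a random index $i$ with probabilities proportional to $\rho_i$, and let $\yb$ be $\vb_i$ minus its mean. Put $\wb_i:=\zb_i-\mathbf c-\beta\vb_i$, with $\mathbf c\in\R^3$ and $\beta\in\R$ chosen so that the random vector $\wb=\wb_i$ satisfies $\Ex\wb=\mathbf 0$ and $\Ex\,\yb\cdot\wb=0$. Replacing $\zb_i$ by $\wb_i$ does not change $\mathcal C$. For an independent copy $(\yb',\wb')$, the vectors $\yb\times\wb+\yb'\times\wb'$ and $\yb\times\wb'+\yb'\times\wb$ are orthogonal in $L^2$. Hence
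\begin{align*}
\Ex|(\yb-\yb')\times(\wb-\wb')|^2&\ge\Ex|\yb\times\wb'+\yb'\times\wb|^2\\
&=2\Ex|\yb\times\wb'|^2+2|\Ex\,\yb\otimes\wb|^2\ge2\vartheta_\rho\Ex|\wb|^2 .
\end{align*}
Since $1+|\vb_i-\vb_j|^2\le2/(\rho_i\rho_j)$, this gives $2\mathcal C\ge\bar\rho\,\vartheta_\rho\sum_i\rho_i|\wb_i|^2$. By tangency $|Z|^2=\sum_i\zb_i\cdot\wb_i$, and the Cauchy--Schwarz inequality concludes the proof. \qed

\medskip
Entropy and entropy production are now compared along the heat flow, a method due to Toscani and Villani \cite{tv,vilC}.

\begin{lm}\label{lm:entropy}
Let $g=h_t$ with $t\ge1$, and put $J(\tau):=\int\mathcal C(V,\nabla Q_\tau g)/Q_\tau g\,\ud\sigma$.
\begin{enumerate}
\item[i)] If $R\ge1$ and $\{\emax>R\}$ has negligible $g\sigma$-measure, then $\int_0^\infty J\,\ud\tau\le CR^\alpha D(g)+\negl$.
\item[ii)] If $\Phi\equiv1$ and $\tau_1\le1$, then $\int_0^{\tau_1}J\,\ud\tau\le C\tau_1^{s/2}D(g)$.
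\item[iii)] Let $\tau_*\le\tau_1\le N$. Suppose that $|Z|^2\le B\,\mathcal C(V,Z)$ for all tangent $Z$, outside a set of $V$ whose $(Q_\tau g)\sigma$-measure is negligible for $\tau\le\tau_1$. Then
$$H(g)\le H(Q_{\tau_1}g)+B\int_0^{\tau_1}J\,\ud\tau+\negl .$$
\end{enumerate}
\end{lm}

\noindent\emph{Proof}: For $u\in(0,\infty]$, let $\Pi_u^{ij}$ be the heat semigroup of $S^2$ at time $u$, acting on the variable $\nb$ of the pair $(i,j)$. It is a mixture of the $K_x^{ij}$, so it commutes with $Q_\tau$. Let $\iota_{ij}$ and $\Ent_{ij}$ denote Fisher information and entropy in the variable $\nb$ alone. In particular, $\int\Ent_{ij}(g)\,\ud\sigma=H(g)-H(\Pi_\infty^{ij}g)$.

For smooth positive $f$, the quantity $|\nabla f|^2$ is the sum of $2r^{-2}|\nabla_\nb f|^2$ and of squares of derivatives that commute with $\Pi_u^{ij}$. By convexity, the contribution of the latter to $I$ does not increase under $\Pi_u^{ij}$. Together with (\ref{eq:heat2}) on $S^2$, this gives
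\begin{equation}\label{eq:pairI}
I(f)-I(\Pi_u^{ij}f)\ge\int\frac2{1+r^2}\big[\iota_{ij}(f)-\iota_{ij}(\Pi^{ij}_uf)\big]\ud\sigma\ge0,
\end{equation}
and $\iota_{ij}(\Pi_u^{ij}f)\le u^{-1}\Ent_{ij}(f)$. Apply (\ref{eq:pairI}) to $f=Q_\tau g$ and integrate in $\tau$ by means of (\ref{eq:heat1}). The case $u=\infty$ shows that $\int\Ent_{ij}(Q_\tau g)\,\ud\sigma$ is non-increasing in $\tau$. Since $2|\nabla_\nb f|=|(\vb_i-\vb_j)\times(\nabla_if-\nabla_jf)|$, summation over the pairs gives
\begin{equation}\label{eq:JH}
\int_0^\infty J\,\ud\tau\le2\mathcal H_\infty,\qquad\int_0^{\tau_1}J\,\ud\tau\le2\mathcal H_u+\frac{4\tau_1}u\mathcal H_\infty,
\end{equation}
where $\mathcal H_u:=N^{-1}\sum_{i<j}[H(g)-H(\Pi_u^{ij}g)]$.

On each two-dimensional sphere, the entropy lost under $\Pi_u^{ij}$ is at most $\int(g-\Pi_u^{ij}g)\log g$. The mixing density of $x$ is $2x\le Cb(x)$ for $u=\infty$. For $u\le1$, the Gaussian bound on the heat kernel shows that it is at most $Cxu^{-1}e^{-cx^2/u}\le Cu^sb(x)$. If $\Phi\equiv1$, then $\mathcal H_\infty\le CD(g)$ and $\mathcal H_u\le Cu^sD(g)$, and ii) follows with $u=\sqrt{\tau_1}$.

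For i), note that $\Phi(r)\ge cR^{-\alpha}$ when $r^2\le4R$. These spheres contribute at most $CR^\alpha D(g)$ to $\mathcal H_\infty$. The set $\{r^2>4R\}$ lies in $\{\emax>R\}$, so it has negligible $g\sigma$-measure $w$. As in the proof of (\ref{eq:bad}), it contributes at most $w(N^2+\log(1/w))$ to $\int\Ent_{ij}(g)\,\ud\sigma$. This proves i).

For iii), write $H(g)=H(Q_{\tau_1}g)+\int_{\tau_*}^{\tau_1}I(Q_\tau g)\,\ud\tau+\negl$. Use (\ref{eq:bad}) on the exceptional set, noting that $\int_{\tau_*}^N\ud\tau/\tau\le2N^3$. \qed

\medskip
Such estimates are turned into decay as follows. Suppose that $H(h_t)\le\ell D(h_t)+\beta$ on $[t_0,t_0+6\ell\log N]$, with $t_0\ge1$. By (\ref{eq:Htheorem}), $H(h_{t+\ell})\le\frac12(H(h_t)+\beta)$ within this interval. Since $H(h_{t_0})\le N^2$, it follows that
\begin{equation}\label{eq:halving}
H(h_{t_0+6\ell\log N})\le\beta+N^{-1}.
\end{equation}

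\subsection{Proof of Theorem \ref{thm:soft} (relaxation without fast molecules)}

\begin{lm}\label{lm:dust}
Assume (\ref{eq:Phi}). There is a constant $C$ such that, for all $t>0$ and $\varepsilon\in(0,1]$, uniformly over the densities supported in $\{\emax\le3N\varepsilon\}$,
$$\tfrac12\|h_{tT_N}-1\|_1\le C\varepsilon^{\alpha/2}/t+o(1).$$
\end{lm}

\noindent\emph{Proof}: Let $\delta\le\eta/64$ be a small number, to be fixed at the end in terms of $\alpha$ and $\eta$ only.

\emph{Step 1: the largest energy falls below $N^\delta$.} Take $p:=5/\delta$. Since $\emax\le S_p^{1/p}$, (\ref{eq:moments}) gives $LS_p\le-cS_p^{1-\alpha/p}+CN$. By concavity of $y^{\alpha/p}$, it follows that $L(S_p^{\alpha/p})\le-c$ on $\{S_p>N^2\}$. Initially $S_p^{\alpha/p}\le\varepsilon^{\alpha/2}T_N$. Thus the hitting time $\varrho$ of $\{S_p\le N^2\}$ has mean at most $C\varepsilon^{\alpha/2}T_N$. Put $t_1:=tT_N/2$. From $LS_p\le CN$ and $\alpha<2$,
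$$\Ex[S_p(V(t_1));\varrho\le t_1]\le N^2+CNt_1\le N^3 .$$
So $\emax\le N^\delta$ at time $t_1$, outside an event of probability $C\varepsilon^{\alpha/2}/t+N^{-2}$.

By linearity and the semigroup property, it remains to show that densities $h$ supported in $\{\emax\le N^\delta\}$ reach equilibrium in time $o(N^\alpha)$. Fix such an $h$ and put $R:=N^{2\delta}$. By (M), $\emax\le R$ up to time $N^2$, outside a negligible event.

\emph{Step 2: the velocities are not aligned.} Put $\Sigma:=N^{-1}\sum_i\vb_i\otimes\vb_i$ and $Y:=9-\tr\Sigma^2$. If $\mu$ is the largest eigenvalue of $\Sigma$, then $3(3-\mu)\le Y\le6(3-\mu)$. A collision changes $\Sigma$ by $r^2(\nb_*\otimes\nb_*-\nb\otimes\nb)/(2N)$. Averaging over $\kb$ gives
\begin{equation}\label{eq:stress}
L\Sigma=-\frac{3\lambda}{2N^2}\sum_{i<j}\Phi(r)\,r^2\big(\nb\otimes\nb-\tfrac13\mathrm{Id}\big).
\end{equation}
On $\{\emax\le R\}$, the jumps of $Y$ are $O(R/N)$, $\Gamma(Y)=O(R^2/N)$, and
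$$LY=\frac{3\lambda}{N^2}\sum_{i<j}\Phi(r)\,r^2(\nb\cdot\Sigma\nb-1)+O(R^2/N).$$
In particular $LY\ge-C$.

Suppose $Y\le1$, and let $\nb_\perp$ be the component of $\nb$ orthogonal to the leading eigenvector of $\Sigma$. Then $\nb\cdot\Sigma\nb-1\ge1-2|\nb_\perp|^2$, while
$$N^{-2}\sum_{i<j}r^2=3,\qquad N^{-2}\sum_{i<j}r^2|\nb_\perp|^2=3-\mu\le Y .$$
Splitting the pairs according to whether $r\le Y^{1/4}$, and using (\ref{eq:Phi}), gives $N^{-2}\sum\Phi r^2|\nb_\perp|^2\le CY^{\eta/4}$. Since $\Phi\ge cR^{-\alpha}$, one obtains $LY\ge cR^{-\alpha}$ whenever $Y\le y_0:=R^{-8/\eta}$.

For $F:=e^{-\sqrt NY}$ one has $LF\le F\,[-\sqrt N\,LY+CN\,\Gamma(Y)]$. Hence, on $\{\emax\le R\}$,
$$LF\le-c\sqrt NR^{-\alpha}F+C\sqrt Ne^{-\sqrt Ny_0}.$$
Since $\sqrt Ny_0\ge N^{1/4}$, (\ref{eq:super}) and Markov's inequality show that $\Pb[Y(V(t))<y_0/2]$ is negligible for $1\le t\le N^2$.

This property survives the heat flow. The entries of $\Sigma-\mathrm{Id}$ are harmonics of degree two, and $|\nabla\Sigma|^2=O(1/N)$. Thus $\Delta Y=4(6-Y)+O(1/N)$ and $|\nabla Y|^2=O(1/N)$. It follows that $\Delta F\le0$ where $Y\le1$, and $\Delta F\le C\sqrt Ne^{-\sqrt N}$ everywhere. Together with (M), this shows that
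\begin{equation}\label{eq:softgood}
\emax\le N^{3\delta},\qquad Y\ge y_0/4
\end{equation}
outside a set of negligible $(Q_\tau h_t)\sigma$-measure, for $1\le t\le N^2$ and $\tau\le N$.

\emph{Step 3: decay of the entropy.} Under (\ref{eq:softgood}), apply Lemma \ref{lm:geom} with $\rho_i=(1+N^{3\delta})^{-1}$, so that $\vartheta_\rho=3-\mu$. It gives $|Z|^2\le CN^{6\delta}y_0^{-1}\mathcal C(V,Z)$. Use Lemma \ref{lm:entropy} i) and iii) with $\tau_1=N$, noting that $H(Q_Nh_t)\le N^2e^{-N}$. The result is
$$H(h_t)\le N^{C_1\delta}D(h_t)+\negl\qquad(1\le t\le N^2),$$
with $C_1:=11+16/\eta$. Fix $\delta$ so that $C_1\delta<\alpha$. By (\ref{eq:halving}) and Pinsker's inequality, $\|h_t-1\|_1\to0$ at $t=1+6N^{C_1\delta}\log N=o(N^\alpha)$. \qed

\subsection{Proof of Theorem \ref{thm:soft} (the limit profile)}

Write $a_i(V):=e_i/(3N)$. Fix $t>0$, $\varepsilon\in(0,1/2)$ and a smooth $f:[0,1]\to[0,1]$ equal to $1$ on $[0,\varepsilon]$ and to $0$ on $[2\varepsilon,1]$. Let $u(t,a)$ be the mean of $\prod_if(X_i(t))$ for the fragmentation started from a single mass $a$. The claim is that, uniformly in the initial density,
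\begin{equation}\label{eq:duality}
\Ex\prod_if\big(a_i(V(tT_N))\big)-\Ex\prod_iu\big(t,a_i(V(0))\big)\longrightarrow0 .
\end{equation}

First, $u=1$ for $a\le\varepsilon$. By self-similarity, $u(t,a)=w(ta^{-\alpha},a)$, where $w(t,a):=\Ex\prod_if(aX_i(t))$ and $X$ starts from a unit mass. At most $1/\varepsilon$ factors differ from $1$. By (\ref{eq:frag}) and the Feller property, both partial derivatives of $w$ exist and are continuous. So $u\in C^1$, and $\prod_iu(t,a_i)$ solves the backward equation for $\mathcal F$.

Given $\delta>0$, choose a smooth $\tilde u$ on $[0,t]\times[0,1]$, equal to $1$ for $a\le\varepsilon/2$, with $\|\tilde u-u\|_{C^1}\le\delta$. Put $F(t',a):=\prod_i\tilde u(t',a_i)$. The bracket in (\ref{eq:frag}) changes by $O(\delta x^2)$ when $u$ is replaced by $\tilde u$. Hence $|\partial_{t'}F-\mathcal FF|\le C\delta$, with $C$ independent of $\delta$.

Now regard $F$ as a function of $V$ and compare $T_NLF$ with $\mathcal FF$, as in the proof of Lemma \ref{lm:ui}. A pair contributes only if its faster member $i$ has $a_i\ge\varepsilon/4$, and there are at most $4/\varepsilon$ such indices. By (\ref{eq:taylor}), $|K_x^{ij}F-F|\le C_\delta x^2r^2/N$. Fix $\varepsilon'<\varepsilon/8$. There are at most $1/\varepsilon'$ partners with $a_j>\varepsilon'$, and each contributes at most
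$$C_\delta N^{\alpha-2}\Phi(r)r^2\le C_\delta\max\{N^{\alpha-2},N^{-1}\}=o(1).$$
For every other partner, $T_N\Phi(r)=a_i^{-\alpha}+O(\sqrt{\varepsilon'})$, and the outgoing fractions are $(1-x^2)a_i$ and $x^2a_i$ up to $O(\sqrt{\varepsilon'})$. Split the integral in $x$ at a small $x_0$, and let $N\to\infty$, $\varepsilon'\to0$, $x_0\to0$ in this order. This gives $T_NLF-\mathcal FF\to0$ uniformly. Lemma \ref{lm:exist}, applied to $F(t-t',a(V(t'T_N)))$ for $0\le t'\le t$, bounds the difference in (\ref{eq:duality}) by $C\delta+o(1)$. The claim follows.

\emph{Upper bounds.} Let $0<t'<t$. Since $u(t',a)\ge\Pb[\zeta\le t'a^{-\alpha}]$, (\ref{eq:duality}) gives
$$\Pb\big[\emax(V(t'T_N))>6N\varepsilon\big]\le1-\Ex\prod_iu\big(t',a_i(V(0))\big)+o(1)\le\mathfrak d(t')+o(1).$$
Apply Lemma \ref{lm:dust} during the remaining time $(t-t')T_N$, and let $\varepsilon\to0$. This gives $\limsup d_N(tT_N)\le\mathfrak d(t')$. For the data $h^N$, the mean of $\prod_iu(t',a_i(V(0)))$ converges to $\prod_iu(t',a_i)$. The same argument then gives the bound $\mathfrak d_a(t')$.

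\emph{Lower bounds.} Since $\int S_2\,\ud\sigma\le CN$, the $\sigma$-mean of $\prod_if(a_i(V))$ tends to $1$. By (\ref{eq:duality}),
$$\liminf_N\tfrac12\|h^N_{tT_N}-1\|_1\ge1-\prod_iu(t,a_i)\ge\Pb_a[X_1(t)\ge2\varepsilon].$$
The right-hand side increases to $\mathfrak d_a(t)$ as $\varepsilon\to0$. Every $a\in\mathcal S$ is the limit of the fractions of suitable symmetric densities. Indeed, if $a$ has finitely many non-zero terms and sum less than $1$, give these energies to finitely many molecules. Let the others carry the remaining energy and the opposite momentum, with bounded speeds. Then take a symmetric density supported near the permutations of this configuration. A diagonal argument covers general $a$. Thus $\liminf d_N^{\rm sym}(tT_N)\ge\mathfrak d(t)$ for every $t>0$, and the stated limits follow.

\emph{Properties of the profile.} The last bound and Lemma \ref{lm:dust} with $\varepsilon=1$ give $\mathfrak d(t)\le C/t$. Next, follow the fragment that always takes the share $1-x^2$. It is a time change of $e^{-\chi}$, where $\chi$ is a subordinator without drift or killing. The clock runs at speed at most $2^\alpha$ while the fragment is at least $1/2$. Hence
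$$\mathfrak d(t)\ge\Pb[\zeta>t]\ge\Pb[\chi(2^\alpha t)<\log2].$$
This probability is positive for all $t$ and tends to $1$ as $t\to0$. The proof of Theorem \ref{thm:soft} is complete. \qed

\subsection{Proof of Theorem \ref{thm:maxwell} (lower bound)}

From now on $\Phi\equiv1$. For $\delta>0$, put $R:=N^\delta$ and introduce the truncated energies
$$\tilde e_i:=e_i\Big(\frac{e_i}{R+e_i}\Big)^{1/\delta},\qquad\tilde S_p:=\sum_i\tilde e_i^{\,p}\qquad(2\le p\le3).$$
The function $G(e)=\tilde e^{\,p}$ satisfies the hypotheses of Lemma \ref{lm:ui} with $K$ independent of $N$. Moreover, $NG(1)\le1$ and $G(e)/e^p$ is increasing. By dominated convergence, $\mathcal AG(e)/G(e)\to-\varphi(p)$ as $e/R\to\infty$. Where $e/R$ is bounded, $|\mathcal AG|\le CG\le CR^{p-p'}\tilde e^{\,p'}$ for $2\le p'<p$. Hence, for every $\delta'>0$,
\begin{gather}
L\tilde S_p\le-(\varphi(p)-\delta')\tilde S_p+C,\label{eq:up}\\
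L\tilde S_p\ge-(\varphi(p)+\delta')\tilde S_p-CR^{p-p'}\tilde S_{p'}-C,\qquad\Gamma(\tilde S_p)\le C\tilde S_{p_*}^{2p/p_*}.\label{eq:down}
\end{gather}
The argument below adapts the use of additive martingales for the largest fragment in \cite{bertA}.

Let $T:=(1-\varepsilon)t_N$ and $\delta:=\varepsilon/8$. Since $\varphi'(p_*)=\kappa$, one can choose $2<p'<p<p_*$ such that the slope $\kappa':=(\varphi(p)-\varphi(p'))/(p-p')$ satisfies $e^{\kappa'T}\le N^{1-\varepsilon/2}$. Note that $\varphi(p)<\kappa p$. Take $\delta'$ small in terms of $\varepsilon,p,p'$.

Let $n\sim N^\delta$ be even and put $E_0:=N/n$. Give $n$ molecules the velocities $\pm\sqrt{E_0}\,\ub$, half with each sign, and let the others share the remaining energy with bounded speeds and zero momentum. Let $h$ be a symmetric density supported close to the permutations of this configuration. Then $\tilde S_q(V(0))=(1+o(1))nE_0^q$ for $q\in\{p',p,p_*\}$. Also $E_0e^{-\kappa T}\to\infty$.

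With $y(t):=nE_0^pe^{-(\varphi(p)+\delta')t}$, (\ref{eq:down}) gives
\begin{equation}\label{eq:lower}
\frac{\tilde S_p(V(T))}{y(T)}\ge1-o(1)+M_T-C\int_0^T\frac{R^{p-p'}\tilde S_{p'}(V(t))+1}{y(t)}\,\ud t,
\end{equation}
where $M$ is a martingale with bracket $\int\Gamma(\tilde S_p)\,y^{-2}\,\ud t$. By (\ref{eq:up}), $\Ex\tilde S_{p'}(V(t))\le CnE_0^{p'}e^{-(\varphi(p')-\delta')t}$ for $t\le T$. So the mean of the last term in (\ref{eq:lower}) is at most
$$CT\big(Re^{\kappa'T}/E_0\big)^{p-p'}e^{2\delta'T}\le CT\,N^{-\varepsilon(p-p')/4+2\delta'/\kappa}=o(1).$$
By (\ref{eq:up}) and the maximal inequality for (\ref{eq:super}), with probability $1-o(1)$,
$$\tilde S_{p_*}(V(t))\le(\log N)\,nE_0^{p_*}e^{-(\kappa p_*-\delta')t}\qquad\text{for all }t\le T .$$
Until this bound fails, the bracket of $M$ is at most
$$C(\log N)^2\,n^{2p/p_*-2}\int_0^\infty e^{-2(\kappa p-\varphi(p)-2\delta')t}\,\ud t=o(1).$$
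Therefore $\tilde S_p(V(T))\ge y(T)/2\ge1$ with probability $1-o(1)$. On the other hand,
$$\int\tilde S_p\,\ud\sigma\le N^{-p}\int S_{p+p/\delta}\,\ud\sigma\le CN^{1-p}=o(1).$$
The event $\{\tilde S_p\ge1\}$ thus shows that $d_N^{\rm sym}(T)\to1$.

\subsection{Proof of Theorem \ref{thm:maxwell} (the empirical measure)}

Let $m:=N^{-1}\sum_i\delta_{\vb_i}$, let $\gamma$ be the standard Gaussian measure on $\R^3$, and put $A:=\Sigma-\mathrm{Id}$. By Lemma \ref{lm:phi} there is $p_0\in(1,3/2)$ with $\varphi(p_0)>\kappa$. A Hilbert version of the Fourier metrics of \cite{gtw} will be used. Put
$$\|f\|^2:=\int_{\R^3}\frac{|f(\xib)|^2}{|\xib|^{3+4p_0}}\,\ud\xib,\qquad \ell_A(\xib):=-\tfrac12(\xib\cdot A\xib)\,\hat\gamma(\xib),\qquad U:=\hat m-\hat\gamma-\ell_A .$$
One has $U=N^{-1}\sum_i\psi(\vb_i)$, where
$$\psi(\vb)(\xib):=e^{i\xib\cdot\vb}-\hat\gamma(\xib)\big[1+i\xib\cdot\vb-\tfrac12(\xib\cdot\vb)^2+\tfrac12|\xib|^2\big].$$
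This expression is $O(|\xib|^3)$ at the origin. Since $4<4p_0<6$, the map $\psi$ is $C^2$ with values in the Hilbert space, and $\|\psi(\vb)\|\le C(1+|\vb|)^3$, $\|\nabla\psi(\vb)\|\le C(1+|\vb|)^2$.

Let $L_x:=N^{-1}\sum_{i<j}(K_x^{ij}-1)$. Bobylev's identity \cite{bob} reads $L_x\hat m=\langle\hat m_+\hat m_-\rangle-\hat m$. The subscripts denote evaluation at $\xib_-=(\xib\cdot\omb)\omb$ and $\xib_+=\xib-\xib_-$, and the average is now over the unit vectors $\omb$ with $\xib\cdot\omb=x|\xib|$. As in (\ref{eq:stress}), $L_xA=-3x^2(1-x^2)A$. Since $A$ is traceless, one also has
$$\langle\ell_{A+}\hat\gamma_-+\hat\gamma_+\ell_{A-}\rangle-\ell_A=-3x^2(1-x^2)\,\ell_A .$$
Using $\hat\gamma_+\hat\gamma_-=\hat\gamma$, one finds
$$L_xU=\langle U_+\hat\gamma_-+\hat m_+U_-\rangle-U+\langle(\hat m-\hat\gamma)_+\,\ell_{A-}\rangle .$$
By scaling and rotation invariance, the first average has norm at most $[(1-x^2)^{p_0}+x^{2p_0}]\,\|U\|$. The last one is bounded pointwise by $Cx^2|A||\xib|^2\min\{1,|\xib|^2\}$, so its norm is at most $Cx^2|A|$. Hence
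$$\mathrm{Re}(U,LU)\le-\varphi(p_0)\|U\|^2+C|A|\,\|U\|,\qquad LA=-\tfrac32\lambda A .$$
Both rates exceed $\kappa$. For a large constant $C_0$, the vector $\Xi:=(U,C_0A)$ thus satisfies $\mathrm{Re}(\Xi,L\Xi)\le-\kappa\|\Xi\|^2$. Its jumps are bounded by $Cx(1+e_i+e_j)^{3/2}/N$. Therefore, for every integer $k\ge1$,
\begin{equation}\label{eq:Xi}
L\|\Xi\|^{2k}\le-2k\kappa\|\Xi\|^{2k}+C_k\Big(\|\Xi\|+\frac{\emax^{3/2}}N\Big)^{2k-2}\,\frac{N+S_3}{N^2}.
\end{equation}
Define the set of \emph{typical} configurations by $\mathcal T(R):=\{\emax\le R,\ N\|\Xi\|^2\le R\}$. On this set, Plancherel's formula gives, in terms of the Sobolev norm of order five,
\begin{equation}\label{eq:test}
\Big|\int f\,\ud(m-\gamma)\Big|\le C(R/N)^{1/2}\|f\|_{H^5(\R^3)} .
\end{equation}

\begin{lm}\label{lm:typical}
There is a sequence $R_N=N^{o(1)}$ such that $\Pb[V(t_N)\in\mathcal T(R_N)]\to1$, uniformly in $h$. If $h$ is supported in $\mathcal T(R_N)$, then $\Pb[V(t)\notin\mathcal T(N^\delta)]$ is negligible for $t\le N$ and every fixed $\delta>0$.
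\end{lm}

\noindent\emph{Proof}: Use (\ref{eq:up}) with $p=p_*$ and $\delta'=\delta$, together with the maximal inequality for (\ref{eq:super}). With probability $1-o(1)$,
$$\tilde S_{p_*}(V(t))\le N^{\delta+\delta/\kappa}(Ne^{-\kappa t})^{p_*}\qquad\text{for all }t\le t_N .$$
Recall that $e_i\le C\tilde e_i$ when $e_i\ge N^\delta$, and that $p_*<3$. Since $\delta$ is arbitrary, there is $R'_N=N^{o(1)}$ such that, with probability $1-o(1)$,
$$\emax\le R'_NNe^{-\kappa t},\qquad S_3\le R'_N(N+N^3e^{-3\kappa t})\qquad\text{for all }t\le t_N .$$
Let $\varrho$ be the first time at which one of these bounds fails. On $\SN$ one always has $\|\Xi\|^2\le CN$. By (\ref{eq:Xi}) with $k=1$ and (\ref{eq:super}),
$$N^2\,\Ex\big[\|\Xi(V(t_N))\|^2;\varrho>t_N\big]\le CN+\frac{CR'_N}{N^2}\int_0^{t_N}e^{2\kappa t}(N+N^3e^{-3\kappa t})\,\ud t\le CR'_NN .$$
The first assertion follows with $R_N:=R'_N\log N$.

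For the second, stop the process when $\emax$ exceeds $N^{\delta/4}$. By (M), this happens before time $N$ with negligible probability. Until then, (\ref{eq:Xi}) and Young's inequality give $L\|\Xi\|^{2k}\le C_kN^{(-1+3\delta/4)k}$. Markov's inequality, with $k$ arbitrarily large, concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm:maxwell} (upper bound)}

It remains to pass from typical configurations to total variation. Two regularizations of $h_t$ are used. One is $Q_\tau h_t$, a density w.r.t.\ $\nu=\sigma$. The other is $O_\tau h_t$, the density w.r.t.\ $\nu=\gamma^{\otimes N}$ of the Ornstein--Uhlenbeck process $\ud V=\sqrt2\,\ud B-V\ud\tau$ in $\R^{3N}$, started from $h_t\sigma$. In both cases put, for integers $p\ge0$,
$$\Psi_p(V,Z):=\sum_ie_i^p|\zb_i|^2,\qquad I_p(g):=\int\frac{\Psi_p(V,\nabla g)}g\,\ud\nu .$$

\begin{lm}\label{lm:fisher}
Let $g$ be $Q_\tau h_t$ or $O_\tau h_t$, with $\tau>0$ fixed. For $p\ge1$ there are positive constants $A_p,C_p$, with $A_p\to\infty$ as $p\to\infty$, such that
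$$\frac{\ud I_0(g)}{\ud t}\le-\frac\lambda2\int\frac{\mathcal C(V,\nabla g)}g\,\ud\nu,\qquad
\frac{\ud I_p(g)}{\ud t}\le-A_pI_p(g)+C_p\int\frac{\sum_ie_i^p}N\,\frac{|\nabla g|^2}g\,\ud\nu .$$
\end{lm}

\noindent\emph{Proof}: Both smoothing kernels are invariant under simultaneous rotations of their two variables. Hence $K_x^{ij}$ acts in the same way on either variable, and $g$ is a smooth positive solution of $\partial_tg=Lg$. In the Gaussian case $g\nu$ is a mixture of Gaussians with centres in a compact set, which justifies differentiation under the integrals below. On the sphere, extend $g$ so that it is invariant under dilations and common translations. Its Euclidean gradient is then tangential.

Put $\mathrm M:=(\nb\cdot\nb_*)\mathrm{Id}+\nb_*\otimes\nb-\nb\otimes\nb_*$. Then $\mathrm M\nb=\nb_*$, and $\mathrm M(\ub\times\nb)=\ub\times\nb_*$ for $\ub\perp\nb$. Let $Z\mapsto Z_*=\mathcal MZ$ be the linear map that multiplies $\zb_j-\zb_i$ by $\mathrm M$, and fixes $\zb_i+\zb_j$ and the other components. Since $K_x^{ij}$ commutes with dilations and rotations of $\vb_j-\vb_i$,
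$$\nabla K_x^{ij}g(V)=\langle\mathcal M^{T}\nabla g(V_*)\rangle,$$
an identity due to Villani \cite{vilF}. The transpose $\mathcal M^T$ is the map attached to the reverse collision. The function $(Z,y)\mapsto\Psi_p(V,Z)/y$ is convex for $y>0$. So Jensen's inequality and reversibility give
$$I_p(K_x^{ij}g)\le\int\frac{\langle\Psi_p(V_*,\mathcal M\nabla g(V))\rangle}{g(V)}\,\ud\nu .$$
By convexity, the derivative of $I_p$ at $g$ in the direction $K_x^{ij}g-g$ is at most $I_p(K_x^{ij}g)-I_p(g)$. All averages over $\kb$ are even in $\theta$, so that $K_x^{ij}g-g$, its gradient and the next integrand are $O(x^2)$. Consequently
$$\frac{\ud I_p(g)}{\ud t}\le\frac1N\sum_{i<j}\int\frac{\Theta^{p}_{ij}(V,\nabla g)}g\,\ud\nu,\qquad
\Theta^{p}_{ij}:=\int_0^1\langle\Psi_p(V_*,Z_*)-\Psi_p(V,Z)\rangle\,b\,\ud x .$$
From $|\mathrm M\yb|^2=|\yb|^2-\sin^2\theta\,(\yb\cdot(\nb\times\kb))^2$ one gets $\Theta^{0}_{ij}=-\frac\lambda2|\nb\times(\zb_j-\zb_i)|^2$. This proves the first inequality.

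Put $A_p:=\frac14\int_0^1[1-\max\{x^2,1-x^2\}^p]\,b\,\ud x$. It tends to infinity because $b$ is not integrable. The second inequality follows by summing
\begin{equation}\label{eq:pairpsi}
\Theta^{p}_{ij}\le-2A_p\big(e_i^p|\zb_i|^2+e_j^p|\zb_j|^2\big)+C_p\big(e_i^p|\zb_j|^2+e_j^p|\zb_i|^2\big).
\end{equation}
To prove (\ref{eq:pairpsi}), assume by homogeneity that $e_j\le e_i=1$ and $|\zb_i|^2+|\zb_j|^2=1$. Then $\Theta^p_{ij}$ is bounded. At $\vb_j=\zb_j=\mathbf 0$ the outgoing energies are $1-x^2$ and $x^2$, and $\mathcal M$ is a contraction, so $\Theta^p_{ij}\le-4A_p$. By continuity and compactness, $\Theta^p_{ij}\le-2A_p$ when $|\vb_j|+|\zb_j|$ is below a fixed threshold. Above that threshold the last bracket in (\ref{eq:pairpsi}) is bounded away from zero, and it suffices to take $C_p$ large. \qed

\medskip
By Lemma \ref{lm:typical}, it is enough to prove the following: for every $\varepsilon>0$, one has $H(h_t)\to0$ at $t=2\varepsilon\log N+1$, uniformly over the symmetric densities $h$ supported in $\mathcal T(R_N)$. Let $a\in(0,1/10]$ be a number to be fixed in Step 3, and put $\tau_0:=N^{-a}$.

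During a time $\tau\le6\tau_0$, either diffusion moves each velocity by at most $N^{-a/4}$, outside a negligible event. Indeed, the drift is linear and each martingale coordinate has bracket at most $2\tau$. Combine this with Lemma \ref{lm:typical} for small $\delta$, and apply (\ref{eq:test}) to functions truncated at $|\vb|\approx N^\delta$. For any fixed $p$ and $\delta>0$, and for $t\le N$ and $\tau\le6\tau_0$, one obtains under both regularized laws
\begin{equation}\label{eq:good}
\emax\le N^\delta,\qquad\sum_ie_i^p\le C_pN,\qquad\vartheta_\rho\ge c\quad\text{for }\rho_i=(1+e_i)^{-1},
\end{equation}
outside a negligible set. Here $c$ is an absolute constant, because the weighted covariance matrix converges to that of $\gamma$. On $\SN$, (\ref{eq:good}) and Lemma \ref{lm:geom} give, for tangent $Z$,
\begin{equation}\label{eq:interp}
\Psi_0^2\le C\,\mathcal C\,(\Psi_0+\Psi_1),\qquad\text{and hence}\qquad\Psi_0\le CN^\delta\,\mathcal C .
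\end{equation}

\emph{Step 1: slow molecules carry little information.} For a fixed radius $r_0\ge1$, let
$$I_{\rm loc}(g):=\sum_i\int_{\{|\vb_i|\le r_0\}}\frac{|\nabla_ig|^2}g\,\ud\gamma^{\otimes N}.$$
The claim is that, for $t\le N$,
\begin{equation}\label{eq:local}
\frac1{\tau_0}\int_{\tau_0}^{2\tau_0}I_{\rm loc}(O_\tau h_t)\,\ud\tau\le C\tau_0^{-9}.
\end{equation}
Since $h_t$ is symmetric, $h_t\sigma$ is a mixture of the laws of $(\vb_{\pi(1)},\dots,\vb_{\pi(N)})$, with $V$ fixed and $\pi$ a uniform permutation. Let $\mathbf P_\tau$ be the Ornstein--Uhlenbeck evolution of one such law. The functional $I_{\rm loc}$ is convex, and it is at most $CN/\tau$ at every $\mathbf P_\tau$. By Lemma \ref{lm:typical}, it suffices to prove (\ref{eq:local}) for $\mathbf P_\tau$ when $V\in\mathcal T(R)$, with $R:=N^{a/2}$.

Let $q_j$ be the Lebesgue density at time $\tau$ of the three-dimensional process started at $\vb_j$, and put $q:=N^{-1}\sum_jq_j$. That $\mathbf P_\tau$ is close to $q^{\otimes N}$ is a known property of permutation mixtures \cite{tp,hnw}. The elementary bound needed here is as follows. Given $\pi(1),\dots,\pi(N-k)$, the next coordinate has as its density the average of the $q_j$ over a uniformly random set of $k$ indices. At each point this average has mean $q$ and variance at most $k^{-1}q\max_jq_j$. Use the chain rule, convexity, and the bound of relative entropy by the $\chi^2$-divergence. This gives
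$$H(\mathbf P_\tau\,|\,q^{\otimes N})\le\sum_{k=1}^N\frac1k\int_{\R^3}\max_jq_j\le C(R/\tau)^{3/2}\log N .$$
Both laws evolve under the same diffusion. By de Bruijn's identity,
$$\int_{\tau_0}^{2\tau_0}\!\!\int\Big|\nabla\log\frac{\mathbf P_\tau}{q^{\otimes N}}\Big|^2\ud\mathbf P_\tau\,\ud\tau\le C(R/\tau_0)^{3/2}\log N .$$
Next, let $f$ be the density of $q$ w.r.t.\ $\gamma$. Apply (\ref{eq:test}) to the transition kernel and to its gradient. On $\{|\vb|\le r_0\}$ this gives $|f-1|+|\nabla f|\le C(R/N)^{1/2}\tau^{-4}=o(1)$. Hence
$$N\int_{\{|\vb|\le r_0\}}|\nabla\log f|^2f\,\ud\gamma\le CR\tau^{-8}.$$
Every coordinate has density $q$ under $\mathbf P_\tau$, so the last two displays prove (\ref{eq:local}).

\emph{Step 2: fast molecules lose their information quickly.} Fix $p$ with $A_p\ge4/\varepsilon$, and let $g=O_\tau h_t$ with $\tau\in[\tau_0,2\tau_0]$. Under $g\gamma^{\otimes N}$, every fixed moment of $|V|$ and of $|\nabla\log g|$ is bounded by a power of $N$. So the set where (\ref{eq:good}) fails makes a negligible contribution in Lemma \ref{lm:fisher}. Also $I_0\le I_{\rm loc}+r_0^{-2p}I_p$. If $r_0$ is large in terms of $p$, then
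$$\frac{\ud I_p(g)}{\ud t}\le-\frac{A_p}2I_p(g)+CI_{\rm loc}(g)+\negl .$$
At $t=0$, convexity gives $I_p(g)\le CNR_N^{p+1}/\tau\le N^2$. Integrate up to $t_1:=\varepsilon\log N$, average over $\tau$, and use (\ref{eq:local}). It follows that $I_0(O_\tau h_{t_1})\le C\tau_0^{-9}$ for some $\tau\in[\tau_0,2\tau_0]$. Fix this $\tau$.

By the Gaussian logarithmic Sobolev and Talagrand inequalities \cite{bgl}, the squared Wasserstein distance of this law from $\gamma^{\otimes N}$ is at most $C\tau_0^{-9}$. To return to the sphere, drive the Ornstein--Uhlenbeck process and (\ref{eq:BM}) by the same Brownian motion, from the same starting point. The projection $\mathrm{Id}-\mathrm P$ has rank $4$, and the two drifts differ by $O(N^{-1/2})$ on $\SN$. By It\^o's formula, the mean squared distance $y$ satisfies $y'\le C-y$. It is therefore bounded for all times, and in the limit $W_2(\gamma^{\otimes N},\sigma)\le C$ for the Euclidean metric. Thus $W_2^2((Q_\tau h_{t_1})\sigma,\sigma)\le C\tau_0^{-9}$. Now (\ref{eq:heat3}) and (\ref{eq:heat2}) give $I_0(Q_{3\tau}h_{t_1})\le C\tau_0^{-11}$. By (\ref{eq:good}) with $\delta=a$ and by (\ref{eq:bad}),
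\begin{equation}\label{eq:start}
(I_0+I_1)(Q_{3\tau}h_{t_1})\le CN^{12a}.
\end{equation}

\emph{Step 3: exponential decay.} The first inequality in (\ref{eq:interp}) implies $\Psi_0\le C_\beta\,\mathcal C+\beta\Psi_1$ for every $\beta>0$. Let $A_1,C_1$ be as in Lemma \ref{lm:fisher}. Choose $\beta$ with $(3C_1+1)\beta\le A_1/2$, and then a small $c_1\in(0,1]$. Under (\ref{eq:good}),
$$-\tfrac\lambda2\,\mathcal C-c_1A_1\Psi_1+3c_1C_1\Psi_0\le-\kappa_1(\Psi_0+c_1\Psi_1),\qquad\kappa_1:=\min\{c_1,A_1/2\}.$$
The constant $\kappa_1$ depends only on $b$. Where (\ref{eq:good}) fails, the same inequality holds with an extra term $C\Psi_0$, whose contribution is negligible by (\ref{eq:bad}). Lemma \ref{lm:fisher} then gives, for $1\le t\le N$,
\begin{equation}\label{eq:decay}
\frac{\ud}{\ud t}(I_0+c_1I_1)(Q_{3\tau}h_t)\le-\kappa_1(I_0+c_1I_1)(Q_{3\tau}h_t)+\negl .
\end{equation}
Fix $a:=\min\{\kappa_1\varepsilon/13,1/10\}$. By (\ref{eq:start}), (\ref{eq:decay}) and (\ref{eq:heat1}), $H(Q_{3\tau}h_t)=o(1)$ uniformly for $2t_1\le t\le N$.

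\emph{Step 4: removal of the regularization.} Apply Lemma \ref{lm:entropy} ii) and iii) with $\tau_1=3\tau$, using the second inequality in (\ref{eq:interp}) with $\delta=as/4$. This gives
$$H(h_t)\le CN^{-as/4}D(h_t)+o(1)\qquad(2t_1\le t\le N).$$
By (\ref{eq:halving}), $H(h_{2t_1+1})\to0$. With Lemma \ref{lm:typical} and Pinsker's inequality, this proves that $d_N^{\rm sym}(t_N+2\varepsilon\log N+1)\to0$ for every $\varepsilon>0$.

Finally, symmetry was used only in Step 1. For an arbitrary density supported in $\mathcal T(R_N)$, take $a=1/10$ and $\tau=\tau_0$. Lemma \ref{lm:reg} and (\ref{eq:heat2}) give $(I_0+I_1)(Q_{3\tau}h_1)\le N^4$, which replaces (\ref{eq:start}). Then (\ref{eq:decay}) and Step 4 show that $d_N(t_N+5\kappa_1^{-1}\log N+2)\to0$. The proof of Theorem \ref{thm:maxwell} is complete. \qed

\end{document}
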